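\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\renewcommand{\theequation}{\roman{equation}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\en}{\mathbf{e}}
\newcommand{\Per}{\mathbf{P}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Leb}[1]{\mathscr{L}^{#1}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\restrict}{\mathbin{\llcorner}}
\DeclareMathOperator{\Der}{D}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\Div}{div}

\title{Rectifiability of higher order for the singular set of area minimizing hypersurfaces}
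\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the singular set of every area minimizing hypersurface of $\R^n$ is covered, up to a set of $\Haus{n-8}$ measure zero, by countably many $n-8$ dimensional submanifolds of class $\infty$. For class $1$ this is a theorem of Simon. We make no hypothesis on the tangent cones: they need not be integrable, strictly stable or strictly minimizing.
\end{abstract}

\paragraph{\small MSC-classes 2020.}{\small 49Q15 (Primary); 28A75, 49Q05, 53A10 (Secondary).}

\section{Introduction}

\paragraph{Motivation.}
A set is \textit{countably $(\Haus{m},m)$ rectifiable of class $k$} if $\Haus{m}$ almost all of it lies in countably many $m$ dimensional submanifolds of class $k$. This notion was introduced in \cite{AS} and characterized through approximate differentiability by Santilli in \cite{San}. Among the examples that motivate \cite{San} are the singular strata of convex sets and the integral varifolds of bounded mean curvature. Both are rectifiable of class $2$, see \cite{Alb} and \cite{Men}. The question is raised in \cite{San} whether stationary integral varifolds are rectifiable of every class. It was answered affirmatively in \cite{BDF}, and according to the recent preprint \cite{Ope} these varifolds are even smooth near almost every point.

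These results on varifolds ignore sets of measure zero, so they say nothing about the shape of the singular set. The classical case is that of an area minimizing hypersurface of $\R^n$. Its singular set has dimension at most $n-8$ by \cite{Fed70}. Simon proved in \cite{Sim95} that it is countably $(\Haus{n-8},n-8)$ rectifiable of class $1$. Naber and Valtorta gave another proof in \cite{NV} and showed that its $\Haus{n-8}$ measure is locally finite. Estimates of class $(1,\alpha)$ were obtained in \cite{Sim93} near cylindrical cones whose Jacobi fields satisfy certain integrability hypotheses. For an arbitrary minimizer we know of no result beyond class $1$. It is natural to ask for rectifiability, rather than for a manifold structure, because for smooth ambient metrics the singular set can be an arbitrary closed subset of a linear subspace, see \cite{Sim23} and \cite{Liu}.

\paragraph{Results of the present paper.}
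Our main result is the following.

\begin{Theorem}\label{main}
Suppose $n\geq 9$, $U\subseteq\R^n$ is open, $T$ is an $n-1$ dimensional locally rectifiable current in $U$ which is locally area minimizing and has no boundary in $U$, and $S$ is the singular set of $T$.

Then there exist countably many $n-8$ dimensional submanifolds $M_j$ of class $\infty$ such that
\[ \textstyle \Haus{n-8}\big(S\sim\bigcup_{j=1}^\infty M_j\big)=0. \]
\end{Theorem}

By \cite{NV} and \cite[3.23]{San} it follows that $S$ is approximately differentiable of every order at $\Haus{n-8}$ almost all of its points. In particular the singular set has an approximate second fundamental form almost everywhere.

At a typical singular point the tangent cone is a cylinder over a minimizing cone $C$ in $\R^8$. We compare the hypersurface with its own Taylor polynomial in the direction of the axis, and we blow up the difference. The difficulty lies in the gaps of the singular set, where the hypersurface is not a graph and the difference could concentrate near the axis. The estimates of \cite{Sim93} exclude concentration relative to an exact cone, but not relative to a curved model. Barriers over a curved model are available when $C$ is strictly stable and strictly minimizing. However, it is not known whether every minimizing cone has these properties. If $C$ lacks them, the cross sections of the model need not be minimizing, and it may be advantageous to resolve the singularity inside a gap.

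We do not exclude this possibility. Instead we show that the area which can be gained in each cross section separately can be gained in all cross sections at once, by a single competitor, see \ref{selection}. This holds around most points of the axis, and it is proved by a finite dimensional reduction and semialgebraic approximation. The gain then cancels from a comparison argument, and what remains is an estimate excluding concentration, see \ref{blowup}. The cost of inserting the competitor can be absorbed because $C$ has dimension seven. In this dimension the two homogeneities of the first Jacobi mode differ by less than $1$ unless $C$ is a quadratic cone, and minimizing quadratic cones are strictly minimizing.

Several ideas come from earlier work. The use of curved models at density points appears in \cite{BDF} for the varifold itself, and expansions of infinite order along a singular set were obtained for the obstacle problem in \cite{FZ}. Our blow up scheme follows \cite{Sim93} and \cite{Sim97}. We rely on the foliation of Hardt and Simon \cite{HS}, which we use as in \cite{SS}. The weighted volumes in \ref{energy} are suggested by the quantitative calibrations of \cite{DM}. The combination of Taylor approximation with semialgebraic geometry is Yomdin's, see \cite{YC}.

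\paragraph{Notation and basic definitions.}
We follow \cite{Fed69}. In particular $\UU(a,\rho)$ and $\B(a,\rho)$ are open and closed balls, and $\sim$ is the difference of sets. For sets of finite perimeter and the regularity of minimizers we refer to \cite{Mag}. Such sets are identified up to null sets, $\partial^*F$ is the reduced boundary of $F$, and $\nu_F$ is its exterior normal.

We put $m=n-8$ and write $z=(x,y)\in\R^8\times\R^m$ and $r=|x|$. The components of a point $a$ are $a_x$ and $a_y$. For functions on open subsets of $\{r>0\}$, or on hypersurfaces therein, we put
\[ \textstyle |f|_j=\sum_{i=0}^j r^i|\Der^if|, \]
and $|f|_{j,1/2}$ is the corresponding scale invariant local H\"older norm. A number is \textit{dyadic} if it is an integer power of $2$. The letter $\Gamma$ denotes constants, and $s\lesssim t$ means $s\leq\Gamma t$. In arguments with sequences we pass to subsequences freely.

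\paragraph{Organization of the paper.}
In section \ref{sec:cones} we recall some facts on minimizing cones and introduce the perimeter relative to a cone. Section \ref{sec:slices} treats the variational problem in a cross section. Section \ref{sec:blowup} contains the blow up theorem. In section \ref{sec:taylor} we derive the Taylor expansions and prove \ref{main}.

\section{Minimizing cones and relative perimeter}\label{sec:cones}

\begin{Definition}
Throughout, $K$ is an open cone of least perimeter in $\R^8$ whose boundary is singular at $0$. Then $C=\partial K\sim\{0\}$ is smooth, with compact connected link $\Sigma$, exterior normal $\nu$ and second fundamental form $\mathbf b$. If $0\neq c\in\R^8$, then $c\bullet\nu$ does not vanish identically. We put $\KK=K\times\R^m$, $\CC=C\times\R^m$ and $L=\Delta_C+|\mathbf b|^2$.

Let $\psi_1>0,\psi_2,\ldots$ be an orthonormal basis of eigenfunctions of $-\Delta_\Sigma-|\mathbf b|^2$, with eigenvalues $\mu_1<\mu_2\leq\ldots$, and let
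\[ \omega_j=(25/4+\mu_j)^{1/2},\qquad\gamma=-5/2-\omega_1. \]
The solutions of $Lv=0$ of the form $f(r)\psi_j$ are spanned by $r^{-5/2\pm\omega_j}\psi_j$, together with $r^{-5/2}(\log r)\psi_1$ if $j=1$ and $\omega_1=0$. The numbers $-5/2\pm\omega_j$ are called \textit{indicial}. For a function $v$ on $C$ we write
\[ \textstyle v^j(r)=r^{5/2}\int_\Sigma v(r\,\cdot)\,\psi_j. \]
\end{Definition}

\begin{Theorem}[Simons, Hardt, Simon, Lin]\label{facts}
The following statements hold.
\begin{enumerate}
\item $0\leq\omega_1\leq1/2$.
\item There is a set $K^+\supseteq K$ of least perimeter in $\R^8$, with smooth boundary at distance $1$ from $0$, whose dilations $sK^+$ decrease to $K$ as $s\to0$. Every set of least perimeter in $\R^8$ containing $K$ is $K$, $\R^8$ or some $sK^+$. Near infinity $\partial K^+$ is the normal graph over $C$ of a function $u^+$ with $r^\gamma\lesssim|u^+|$ and $|u^+|_j=o(r)$. The same holds on the other side, for a set $K^-\subseteq K$ and a function $u^-$.
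\item If $\omega_1=1/2$, then $r^{-2}\lesssim|u^\pm|$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Part (1) is stability combined with the bound $\mu_1\leq-6$ of \cite{Sis}. Part (2) is \cite[2.1, (1.9)]{HS}. If $\mu_1=-6$, then $\Sigma$ is a product of two spheres by \cite{Per}. The cone over $\mathbf S^1\times\mathbf S^5$ is not minimizing and the other two are strictly minimizing, see \cite{Sio}, \cite{HS} and \cite{Lin}. Hence (3) follows from \cite[3.2]{HS}.
\end{Remark}

\begin{Remark}\label{comparison}
Suppose $A$ has least perimeter in $\R^8$, $B$ is $K$ or $sK^+$, and $A\sim B$ is bounded. Comparing $A$ with $A\cap B$ we see that $A\cup B$ has least perimeter, so $A\subseteq B$ by \ref{facts}(2). A symmetric statement holds for $K$ and $sK^-$. In particular $K$ is the only minimizer that agrees with $K$ outside a ball.
\end{Remark}

\begin{Remark}\label{neck}
Suppose $\tau$ is not indicial. By separation of variables, a solution of $Lv=0$ on $C$ with $|v|\lesssim r^\tau$ vanishes. Consequently there is $\Lambda$ with the following property. If $s\geq0$ and the coefficients of an operator $L'$ on $C\cap\{s\leq r\leq1\}$ differ from those of $L$ by at most $1/\Lambda$ in the scale invariant norm of class $1$, then
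\[ \sup_{\Lambda s\leq r\leq1/\Lambda}r^{-\tau}|v|\leq\tfrac12\sup_{s\leq r\leq1}r^{-\tau}|v|+\Lambda\sup_{s\leq r\leq1}r^{2-\tau}|L'v|. \]
Otherwise, rescaling at points where this fails for $\Lambda\to\infty$, we would obtain a nonzero solution of $Lv=0$ on $C$ with $|v|\leq r^\tau$.
\end{Remark}

\begin{Definition}\label{energy}
Let $\pi$ be the nearest point projection onto $C$ in a thin conical neighbourhood of $C$. Let $0\leq\vartheta\leq1$ be smooth, homogeneous of degree $0$, supported in that neighbourhood and equal to $1$ near $C$. Let $d$ be smooth on $\R^8\sim\{0\}$, homogeneous of degree $1$, negative in $K$, positive outside its closure, and equal to the signed distance from $C$ in that neighbourhood. We regard $\vartheta$ and $d$ as functions on $\R^n$ and put $\pi(x,y)=(\pi(x),y)$. For $u:\CC\to\R$ we define
\[ \sub u=\{d<\vartheta\,(u\circ\pi)\}. \]

An \textit{integrand} is a smooth field $g$ of symmetric matrices on an open subset of $\{r>0\}$ such that $|g-1|_5$ is small. We put $\|w\|_g=(gw\bullet w)^{1/2}$ and $\Per_g(F)=\|\nu_F\|_g\,\Haus{n-1}\restrict\partial^*F$. The perimeter for a Riemannian metric $\mathbf g$ corresponds to $g=(\det\mathbf g)\mathbf g^{-1}$. We define
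\begin{gather*}
\xi_g=\vartheta\,\frac{g\Der d}{\|\Der d\|_g},\qquad \Psi_g(w)=\|w\|_g-\xi_g\bullet w\geq0,\qquad h_g=\vartheta\,(\Div\xi_g)\circ\pi,\\
\en_g(F)=\Psi_g(\nu_F)\,\Haus{n-1}\restrict\partial^*F+(\chi_F-\chi_\KK)(\Div\xi_g-h_g)\,\Leb n,\\
\lambda_F=\Psi_1(\nu_F)\,\Haus{n-1}\restrict\partial^*F+r^{-2}|d|\,\Leb n\restrict(F\sd\KK).
\end{gather*}
On $\CC$ the function $h_g$ is the mean curvature of $\CC$ for $\Per_g$. The same notation is used in $\R^8$, that is for $m=0$. An integrand is \textit{split} if it is block diagonal with respect to $\R^8\times\R^m$. Its first block at height $y$ is then denoted by $g^y$.
\end{Definition}

\begin{Remark}\label{basic}
We shall use the following properties.
\begin{enumerate}
\item If $F\sd F'$ is contained in a compact set $W$, the divergence theorem gives
\[ \textstyle \Per_g(F)(W)-\Per_g(F')(W)=\en_g(F)(W)-\en_g(F')(W)+\int(\chi_F-\chi_{F'})h_g. \]
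\item We have $|\en_g(F)|\lesssim\lambda_F$. Moreover $|\en_g(F)-\en_{g'}(F)|\lesssim\tau\lambda_F$ on the set of $z$ such that $|g-g'|_2\leq\tau$ in $\B(z,r/2)$. Indeed $\Div\xi_g-h_g$ vanishes on $\CC$, and $\Psi_g(w)=\|w\|_g(1-\vartheta\cos\theta)$, where $\theta$ is the $g$ angle between $w$ and $\Der d$.
\item If $g$ is split, then $\xi_g=(\xi_{g^y},0)$ and $\Psi_g(w)=\Psi_{g^y}(w_x)+\|w\|_g-\|(w_x,0)\|_g$. By the coarea formula, $\en_g(F)$ is therefore the integral over $y$ of $\en_{g^y}(F_y)$ plus a nonnegative measure. Here $F_y=\{x:(x,y)\in F\}$. If $\partial F_y$ moves smoothly with $y$, the density of this measure is at most $\Gamma$ times the square of the normal velocity.
\item If $F=\sub u$ and $|u|_1/r$ is small, then $\lambda_F$ corresponds to a density on $\CC$ comparable to $(|u|_1/r)^2$. The density of $\en_g(F)$ is a quadratic form in $(u/r,\Der u)$ plus $O((|u|_1/r)^3)$. For $g=1$ this form is $\frac12(|\Der u|^2-|\mathbf b|^2u^2)$.
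\item If $F$ minimizes $\Per_g$, then $\lambda_F(\B(z,\rho))\lesssim\rho^{n-1}$. Suppose moreover that
\[ \textstyle \tau=r^{-n-1}\int_{(F\sd\KK)\cap\B(z,r/2)}|d|+r^2\sup_{\B(z,r/2)}h_g^2 \]
is small. By the density estimates, De Giorgi's theorem and linear elliptic estimates, $F$ then agrees in $\B(z,r/4)$ with some $\sub u$ satisfying $|u|_{1,1/2}\lesssim\tau^{1/2}r$.
\end{enumerate}
\end{Remark}

\begin{Lemma}\label{cutoff}
Suppose $t$ is locally Lipschitzian on $\{r>0\}$, $W=\{0<t<1\}$ is bounded, $r|\Der t|\leq10$ on $W$, and $F$ has locally finite perimeter.

Then there is a set $F'$ which agrees with $\KK$ in $\{t<1/10\}$, agrees with $F$ in $\{t>9/10\}$, and satisfies $\lambda_{F'}(W)\lesssim\lambda_F(W)$.
\end{Lemma}

\begin{proof}
Choose $c>0$ so small that $\vartheta=1$ on the tube $\{|d|<cr\}$ and $t$ varies by less than $1/10$ along those normal segments of the tube which meet $\{1/10\leq t\leq9/10\}$. Let $\Theta$ satisfy $r|\Der\Theta|\lesssim1$, let it equal $1$ where $t\geq8/10$ or $|d|\leq cr/2$, and let it vanish where $t\leq7/10$ and $|d|\geq3cr/4$. Define $F_1$ by $F_1\sd\KK=(F\sd\KK)\cap\{\Theta>\theta\}$. By the coarea formula, for some $0<\theta<1$ the new boundary in $W$ has measure at most $\int_{(F\sd\KK)\cap W}|\Der\Theta|\lesssim\lambda_F(W)$. Thus $\lambda_{F_1}(W)\lesssim\lambda_F(W)$.

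In the tube use the coordinates $(\zeta,s)=(\pi,d)$. Let $\chi$ be a smooth function of $t(\zeta)$ which is $0$ for $t\leq3/10$ and $1$ for $t\geq5/10$. Let $F'\sd\KK$ be the image of $F_1\sd\KK$ under $(\zeta,s)\mapsto(\zeta,\chi s)$. The cofactor of this map sends a normal $(w_\zeta,w_s)$ to $(\chi w_\zeta-sw_s\Der\chi,w_s)$, and $\Psi_1(w)$ is comparable to $|w|-w_s$. Approximating $\chi$ by positive functions we obtain
\[ \textstyle \lambda_{F'}(W)\lesssim\lambda_{F_1}(W)+\int_{\partial^*F_1\cap\{2/10\leq t\leq6/10\}}r^{-2}d^2. \]
To bound the last integral write $1=\Psi_1(\nu_{F_1})+\xi_1\bullet\nu_{F_1}$, and apply the divergence theorem to $r^{-2}d^2\xi_1$ times a cut off function of $t$. This field vanishes on $\CC$ and its divergence is $O(r^{-2}|d|)$. Hence the integral is at most $\Gamma\lambda_{F_1}(W)$.
\end{proof}

\section{The variational problem in a cross section}\label{sec:slices}

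\begin{Definition}\label{functional}
Fix an integer $q\geq1$. Choose $\eta>0$ so small that $5\eta q\leq1$ and $\gamma$ is the only indicial number in $[\gamma-\eta,\gamma+\eta]$. If $\omega_1=1/2$ put $\beta=1/2$. If $\omega_1<1/2$ put $\beta=2\omega_1+3\eta$, and require also $\beta<\min\{1,2\omega_2\}$. In both cases $\beta<1$.

A \textit{competitor} is a set $A\subseteq\R^8$ of locally finite perimeter with $A\sd K\subseteq\B(0,1)$. For an integrand $g$ on $\UU(0,2)\sim\{0\}\subseteq\R^8$ we define
\begin{gather*}
\textstyle N(A)=\int_{\partial^*A}r^\beta\Psi_g(\nu_A)+\int_{A\sd K}r^{\beta-2}|d|,\qquad V(A)=\int_{A\sd K}|d|,\\
J_g(A)=\en_g(A)(\R^8)+\kappa V(A)-\kappa^2N(A),\qquad G_g=-\inf J_g\geq0.
\end{gather*}
The infimum is taken over all competitors. The small number $\kappa>0$ depends only on $K$ and $q$, and it is determined in \ref{almost} and \ref{selection}.
\end{Definition}

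\begin{Definition}
A sign $\pm$ is \textit{fast} if $|u^\pm|\lesssim r^{\gamma+\eta/2}$. The same bound then holds for every $|u^\pm|_j$. By \ref{facts}(3) there is no fast sign if $\omega_1=1/2$.

For a fast sign and small $s>0$ let $S^\pm_s$ be the hypersurface in $\B(0,1)$, with boundary $\Sigma$, obtained from $\partial(sK^\pm)$ by multiplying its graph function by a fixed function of $r$ which is $1$ for $r\leq1/4$ and $0$ for $r\geq1/2$. For functions on $S^\pm_s$ we put
\[ \|v\|=\sup s^{-1}(r/s)^{-\gamma-\eta}|v|_{2,1/2}. \]
Since $r\geq s$ on $S^\pm_s$, we have $|v|_{2,1/2}\leq\|v\|\,r$.
\end{Definition}

\begin{Lemma}\label{minimizers}
There is $\Gamma$, and for each $\tau>0$ there is $\delta_1>0$, with the following property. Suppose $|g-1|_4+r|h|_3\leq\delta_1$, $C$ is critical for the functional $\Per_g(A)+\int_Ah$, and $A\neq K$ minimizes this functional among competitors.

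Then the following two statements hold.
\begin{enumerate}
\item For some fast sign and some $s\leq\tau$, the boundary of $A$ in $\B(0,1)$ is the normal graph over $S^\pm_s$ of a function $v$ with $v|\Sigma=0$ and $\|v\|\leq\tau$.
\item $N(A)\leq\Gamma V(A)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider a sequence $A_i$ with $\delta_1\to0$. Since $\int_B r^{-1}\lesssim\Leb 8(B)^{7/8}$, the usual density estimates and compactness theorem apply also at the origin. By \ref{comparison}, $A_i\to K$. The convergence is of class $3$ away from $0$ and up to $\Sigma$. This follows from the convexity of the ball, the interior and boundary regularity theorems of \cite{DS}, and Schauder estimates.

Fix a small $\delta_0$. Let $s_i\to0$ be the least number such that $A_i$ agrees in $\{r>s_i\}$ with some $\sub u_i$ satisfying $|u_i|_3\leq\delta_0r$. Since $C$ is critical, $u_i$ solves a homogeneous linear equation, to which \ref{neck} applies with the exponents $\gamma+\eta/2$ and $\gamma-\eta$. Both weighted suprema of $u_i$ are therefore attained where $r\leq\Lambda s_i$ or $r\geq1/\Lambda$.

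For the exponent $\gamma+\eta/2$ the second alternative fails for large $i$. Otherwise the normalized $u_i$ would converge to a nonzero solution of $Lv=0$ in $\B(0,1)$ with $v|\Sigma=0$ and $|v|\leq r^{\gamma+\eta/2}$. But every nonzero mode vanishing at $r=1$ is at least of order $r^\gamma$ at $0$. Thus $s_i>0$ and
\begin{equation}\label{decay}
|u_i|_3\lesssim s_i(r/s_i)^{\gamma+\eta/2}.
\end{equation}

The sets $A_i/s_i$ converge to a set $A_\infty$ of least perimeter, and $A_\infty\neq K$ by the choice of $s_i$. Near infinity $A_\infty=\sub u$ with $|u|_3\lesssim r^{\gamma+\eta/2}$, hence $Lu=O(r^{2\gamma+\eta-3})$. Separation of variables, as in \cite{CHS}, gives $u=f(r)\psi_1+o(r^\gamma)$, where $f$ is a multiple of $r^\gamma$, or a combination of $r^\gamma$ and $r^\gamma\log r$ if $\omega_1=0$. If $f=0$, then \ref{comparison} would give $sK^-\subseteq A_\infty\subseteq sK^+$ for every $s$, which is impossible. So $u$ has a sign near infinity, $A_\infty$ lies on one side of $K$ by \ref{comparison}, and $A_\infty$ is a dilation of $K^\pm$ for a fast sign. Therefore the boundaries converge of class $3$ on bounded sets. Together with \eqref{decay}, whose exponent is smaller than $\gamma+\eta$, this proves (1).

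Since $r^{\eta-\gamma}|u|\to\infty$, for large $i$ the supremum of $r^{\eta-\gamma}|u_i|$ exceeds $s_i^{1+\eta-\gamma}$ and is attained where $r\geq1/\Lambda$. By elliptic estimates it is at most $\Gamma V(A_i)^{1/2}$. As there is a fast sign, $\beta=2\omega_1+3\eta$. Hence
\[ \textstyle N(A_i)\lesssim s_i^{7+\beta}+V(A_i)\int_0^1r^{\beta-2\omega_1-2\eta-1}\,dr\lesssim V(A_i). \qedhere \]
\end{proof}

\begin{Remark}\label{almost}
Suppose $|g-1|_5\leq\delta$. Up to additive constants, $J_g$ and $J'=J_g+\kappa V-2\kappa^2N$ are functionals as in \ref{minimizers}, with $\delta_1\lesssim\delta+\kappa$. Here $C$ is critical by \ref{basic}(4). If $\delta$ and $\kappa$ are small, \ref{minimizers}(2) applied to a minimizer of $J'$ gives $\inf J'\geq-G_g$. Hence every competitor satisfies
\[ \en_g(A)(\R^8)+\kappa^2N(A)\leq-G_g+2\big(J_g(A)+G_g\big). \]
\end{Remark}

\begin{Definition}
Suppose $B\subseteq\R^m$ is a ball, $g$ is a split integrand on $\{0<r<2,\ y\in B\}$ and $\theta\geq0$. A set $A\subseteq\R^n$ is a \textit{$\theta$ selection for $g$ over $B$} if $A\sd\KK\subseteq\{r\leq1\}$ and, for all Borel sets $Y\subseteq B$ and all $\rho>0$,
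\begin{gather*}
\lambda_A(\B(0,\rho)\times Y)\leq\Gamma_0\,\rho^7\Leb m(Y),\\
\en_g(A)(\R^8\times Y)+\frac{\kappa^2}2\int_{\R^8\times Y}r^\beta\,d\lambda_A\leq\int_Y(\theta-G_{g^y})\,dy.
\end{gather*}
Here $\Gamma_0$ is a large constant depending only on $K$, $q$ and $m$.
\end{Definition}

\begin{Remark}\label{constant}
If $g$ does not depend on $y$ and $A$ minimizes $J_{g^0}$, then $A\times\R^m$ is a $0$ selection by \ref{minimizers} and \ref{almost}.
\end{Remark}

\begin{Theorem}\label{selection}
Suppose $\kappa$ and $\delta$ are small, $I=[0,1]^m$, and $g$ is a split integrand on $\{0<r<2,\ y\in I\}$ with $|g-1|_5\leq\delta$ and $|\Der_y^ig^y|_j\leq\Gamma_{ij}$ for all $i$ and $j$. Suppose $t>0$ is small, depending on the $\Gamma_{ij}$.

Then there is $Y\subseteq I$ with $\Leb m(Y)\leq t^{1/4}$ such that, for $y_0\in I\sim Y$ and $0<\tau\leq t^2$, we have $\B(y_0,t)\subseteq I$ and the integrand $g(x,y_0+\tau y)$ has a $t^q$ selection over $\B(0,1/t)$.
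\end{Theorem}

\begin{proof}
\textit{Reduction to finitely many parameters.} Fix $S=S_s^\pm$. Let $\mathscr X$ be the space of functions on $S$ with $v|\Sigma=0$ and $\|v\|<\infty$. Let $\mathscr Y$ be the space with norm $\sup s^{-1}(r/s)^{-\gamma-\eta}r^2|f|_{0,1/2}$. The Jacobi operator $L_S:\mathscr X\to\mathscr Y$ has index zero.

By \ref{neck} and Schauder estimates, $\|v\|$ is controlled by $L_Sv$ and the weighted supremum of $v$ over $\{r\leq\Lambda's\}\cup\{r\geq1/\Lambda'\}$, for some $\Lambda'$. Up to a small multiple of $\|v\|$, this supremum is controlled by the weighted values of $v$ at $l$ points, where $l$ does not depend on $s$. These values define a map $E:\mathscr X\to\R^l$ such that $(L_S,E)$ is bounded above and below uniformly in $s$. Its image has codimension $l$, so it is the image of a projection whose norm is bounded in terms of $l$. Thus there is a linear map $E':\R^l\to\mathscr Y\times\R^l$ such that $(v,\mu)\mapsto(L_Sv,Ev)+E'\mu$ is an isomorphism with uniform bounds.

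Let $H_y(v)$ be the Euler--Lagrange expression of $J_{g^y}$ on the graph of $v$. Since $|v|_{2,1/2}\leq\|v\|r$ and $C$ is critical for each $y$, the map $(y,v)\mapsto H_y(v)\in\mathscr Y$ has derivatives of every order bounded near $v=0$, uniformly in $s$. Moreover $H_y(0)$ and $\Der H_y(v)-L_S$ are $O(\delta+\kappa+s^{\eta/2}+\|v\|)$, with constants independent of the $\Gamma_{ij}$. By the implicit function theorem the equation
\[ (H_y(v),Ev)+E'\mu=(0,p) \]
has a unique small solution for $y\in I$ and $p$ in a fixed cube $I'\subseteq\R^l$. All derivatives of $v(y,p)$ are uniformly bounded. Let $A(y,p)$ be the competitor bounded by its graph. Then all derivatives of $J_{g^y}(A(y,p))$ are uniformly bounded too. Every sufficiently small solution of $H_y(v)=0$ belongs to this family.

By \ref{minimizers}(1), every minimizer $A\neq K$ of $J_{g^y}$ belongs to such a family. We may restrict $s$ to a geometric sequence, because $S^\pm_{s'}$ is a graph of norm $O(|\log(s'/s)|)$ over $S^\pm_s$. If $s<t^q$, then $G_{g^y}\lesssim\lambda_A(\R^8)\lesssim s^{7-2\eta}\leq t^{q+1}$. Hence $K$ and $O(|\log t|)$ families with $s\geq t^q$ realize $\inf J_{g^y}$ up to $O(t^{q+1})$, for every $y$.

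\textit{Choice of the parameters.} Let $\alpha=1/(8m+16l)$, and divide $I$ and $I'$ into cubes of side comparable to $t^\alpha$. On each product of two such cubes, and for each family, replace $J_{g^y}(A(y,p))$ by a Taylor polynomial of fixed degree with error $O(t^{q+1})$. Over each small cube of $I$ this gives $O(t^{-\alpha l}|\log t|)$ polynomials $w_j(y,p)$. We add the zero polynomial for $K$.

Choose semialgebraic maps $p_j(y)$ minimizing $w_j(y,\cdot)$ on its closed cube, and let $\underline w_j(y)$ be the minimum. These maps have uniformly bounded complexity, see \cite{YC}. On each line the components of $p_j$ have boundedly many intervals of monotonicity, so $\int|\Der p_j|\lesssim1$. Consider the following subsets of $I$: the boundaries of the small cubes, the boundaries of the sets $\{\underline w_j\leq\underline w_{j'}\}$, the sets near which $p_j$ is not of class $1$, and the sets $\{|\Der p_j|>t^{-1/2}\}$. Each is semialgebraic of bounded complexity and has measure $O(t^{1/2})$. Its boundary lies in an algebraic hypersurface of bounded degree, so by \cite{Won} its $2t$ neighbourhood also has measure $O(t^{1/2})$. Let $Y$ be the part of $I$ covered by these neighbourhoods. Then $\Leb m(Y)\lesssim t^{-1/8}|\log t|^2t^{1/2}$.

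If $y_0\in I\sim Y$, a single $\underline w_j$ is least throughout $\B(y_0,t)$. The corresponding competitors $A_y$ satisfy $J_{g^y}(A_y)+G_{g^y}\leq t^q/2$. Either all $A_y$ equal $K$, or $A_y=A(y,p_j(y))$. In the second case, after the substitution $y\mapsto y_0+\tau y$, the velocity of $\partial A_y$ has norm $O(t^{3/2})$ in $\mathscr X$. The integral of its square is at most
\[ \Gamma t^3s^{7+2\omega_1-2\eta}=\Gamma t^3s^{-5\eta}s^{7+\beta}\leq\Gamma t^2s^{7+\beta}\lesssim t^2N(A_y). \]
By \ref{basic}(3) and \ref{almost}, the set with slices $A_y$ is a $t^q$ selection.
\end{proof}

\begin{Definition}
A set $A\subseteq\R^8$ is a \textit{$\delta$ cone} if there are $x_0\in\B(0,\delta)$ and $w:C\to\R$ such that $A=x_0+\sub w$, $|w|_1\leq\delta r$ everywhere, and $|w|_2\leq\delta r$ where $r\geq2|x_0|$.
\end{Definition}

\begin{Remark}\label{deltacone}
Put $\rho_*=\delta^{-1/2}|x_0|$. In $\{r\geq\rho_*\}$ such a set agrees with some $\sub u$, where $|u-x_0\bullet\nu|_1\lesssim\delta r$ and $|u|_2\lesssim\delta^{1/2}r$. Moreover $\lambda_A(\B(0,2\rho_*))\lesssim\delta\rho_*^7$.
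\end{Remark}

\begin{Lemma}\label{singularslices}
Suppose $\omega_1<1/2$, $\delta_i\to0$, $e_i\to0$, and $g_i$ are integrands on punctured balls exhausting $\R^8\sim\{0\}$ with $|g_i-1|_5\leq\delta_i$. Suppose the competitors $A_i$ are $\delta_i$ cones, $u_i$ are as in \ref{deltacone}, and
\[ J_{g_i}(A_i)+G_{g_i}+N(A_i)\leq e_i^2. \]

Then the following two statements hold.
\begin{enumerate}
\item $G_{g_i}\leq2e_i^2$ for large $i$.
\item If $G_{g_i(\Lambda\,\cdot)}=O(e_i^2)$ for every dyadic $\Lambda\geq1$ and $u_i/e_i\to v$ locally of class $1$ on $C$, then $\int_0^1|\partial_rv^1|^2\,r\,dr\leq\Gamma$, where $\Gamma$ depends only on $K$ and $q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We omit the index $i$. First we show that $J_g(A)$ equals its quadratic part up to $o(e^2)$. Fix $63/20<\sigma<7/2$ such that $1-\sigma$ is not indicial. For dyadic $\rho\in[2\rho_*,1]$ let $a(\rho)$ be the quadratic mean of $|u|_1/r$ over $C\cap\{\rho/2\leq r\leq\rho\}$. Let $\rho_0$ maximize $a(\rho)\rho^\sigma$, and put $a_0=a(\rho_0)$. If $x_0\neq0$, then $a(\rho)$ is comparable to $|x_0|/\rho$ for $\rho\leq\delta^{-1/4}\rho_*$. Since $1<\sigma<7/2$, in every case
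\begin{equation}\label{vertex}
\rho_*=o(\rho_0),\qquad\delta\rho_*^7=o(a_0^2\rho_0^7).
\end{equation}

We claim that $a_0^2\rho_0^7=O(e^2)$. Suppose instead that $e^2=o(a_0^2\rho_0^7)$. Then $\rho_0\to0$, because $a_0^2\rho_0^{7+\beta}\lesssim N(A)$. The functions $w=u(\rho_0\,\cdot)/(a_0\rho_0)$ converge weakly in $W^{1,2}_{\rm loc}(C)$ to some $w_\infty$, which is $O(r^{1-\sigma})$ in quadratic mean. No modification of $A$ lowers $J_g$ by more than $e^2$. By \ref{basic}(4), the functions $w$ therefore minimize $\int|\Der w|^2-|\mathbf b|^2w^2$ up to $o(1)$ under the modifications $w+\zeta$ and $w+\zeta(w_\infty-w)$, for fixed smooth $\zeta$ with compact support. The first kind gives $Lw_\infty=0$. The second gives strong convergence, so $w_\infty\neq0$. This contradicts \ref{neck}.

By interpolation, $|u|_1/r\lesssim a(\rho)^{2/9}$ on each annulus. Moreover $a(\rho)\lesssim\min\{\delta^{1/2},a_0(\rho_0/\rho)^\sigma\}$ and $20\sigma/9>7$. Therefore
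\[ \textstyle \int_{\{r\geq\rho_*\}}(|u|_1/r)^3\lesssim\delta\rho_*^7+\sum_\rho\rho^7a(\rho)^{20/9}\lesssim\delta\rho_*^7+\delta^{1/9}a_0^2\rho_0^7=o(e^2). \]
Let $\tilde u$ be $u$ cut off between $\rho_*$ and $2\rho_*$. Let $\mathcal Q$ be the quadratic part of $\en_g(\sub\,\cdot\,)(\R^8)$. Let $\mathcal Q_\Lambda$ be that of $\en_g+\kappa\Lambda^{-2}V-\kappa^2\Lambda^{-\beta}N$, which is $J_{g(\Lambda\,\cdot)}$ rescaled to $\B(0,\Lambda)$. By \eqref{vertex} and \ref{deltacone}, $J_g(A)=\mathcal Q_1(\tilde u)+o(e^2)$. Hence
\[ -G_g\leq J_g(\sub2\tilde u)=4J_g(A)+o(e^2)\leq4(e^2-G_g)+o(e^2), \]
which proves (1). We also obtain $\mathcal Q(\tilde u)\lesssim e^2$.

If $\omega_1>0$, then $\int(|\tilde u|_1/r)^2\lesssim\mathcal Q(\tilde u)$ by Hardy's inequality, and (2) follows.

Suppose $\omega_1=0$. Let $\zeta=r^{-5/2}f(r)\psi_1$, where $f$ is Lipschitzian with compact support in $(0,\infty)$. For fixed large $\Lambda$ and $M$, test the functional on $\B(0,\Lambda)$ with $\sub(M(\tilde u+e\zeta))$. This gives
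\[ M^2\mathcal Q_\Lambda(\tilde u+e\zeta)\geq-\Lambda^7G_{g(\Lambda\,\cdot)}-o(e^2). \]
Divide by $M^2e^2$ and let $i$, $M$ and $\Lambda$ tend to $\infty$, in this order. We get $\liminf e^{-2}\mathcal Q(\tilde u+e\zeta)\geq0$, and therefore
\[ \textstyle \Gamma+\int_0^\infty\big(2f'\,\partial_rv^1+(f')^2\big)\,r\,dr\geq0. \]
Take $f=0$ for $r\leq s$ and $f=v^1(s)\chi-v^1$ for $r\geq s$, where $\chi=1$ on $(0,1]$ and $\int(\chi')^2r\,dr$ is arbitrarily small. Since $v=0$ for $r\geq1$, this yields $\int_s^1|\partial_rv^1|^2\,r\,dr\leq\Gamma$ for every $s>0$.
\end{proof}

\section{Blow up along the singular set}\label{sec:blowup}

\begin{Theorem}\label{blowup}
Suppose $M\geq1$, $\delta_i\to0$, $e_i\to0$ and $T_i=(\log e_i)^2$. Suppose $g_i$ and $\bar g_i$ are integrands on $\UU(0,T_i)\cap\{r>0\}$, $\bar g_i$ is split, $F_i$ minimizes $\Per_{g_i}$ in $\UU(0,T_i)$, and the following conditions hold.
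\begin{enumerate}
\item $|g_i-1|_5+|\bar g_i-1|_5\leq\delta_i$, and $|g_i-\bar g_i|_2\leq\delta_ir^\beta$ where $r\geq e_i^{2/7}$.
\item $|h_{g_i}|\leq Me_ir^{-2}(1+|z|)^M$, and $\int_{(F_i\sd\KK)\cap\UU(0,\rho)}|d|\leq Me_i^2\rho^M$ for $1\leq\rho\leq T_i$.
\item For every dyadic $\Lambda\geq1$ and all large $i$, the integrand $\bar g_i(\Lambda\,\cdot)$ has an $e_i^2$ selection over $\B(0,T_i/(2\Lambda))$.
\item There are $Y_i\subseteq\R^m$ such that $\Leb m(B\sim Y_i)\to0$ for every ball $B$ and, for $y\in Y_i$, the slice $(F_i)_y$ agrees in $\UU(0,T_i/2)$ with a $\delta_i$ cone.
\end{enumerate}

Then, along a subsequence, $F_i$ agrees with some $\sub u_i$ on compact sets exhausting $\{r>0\}$, the functions $u_i/e_i$ converge locally of class $1$ to some $v:\CC\to\R$, and
\[ \textstyle e_i^{-2}\int_{(F_i\sd\KK)\cap\UU(0,\rho)}|d|\to\frac12\int_{\CC\cap\UU(0,\rho)}v^2\quad\text{for every }\rho>0. \]
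If moreover $h_{g_i}/e_i$ converges locally uniformly on $\CC$ to a polynomial $f$ in $y$, with coefficients depending on $x$, then $(L+\Delta_y)v=f$ and $v$ is a polynomial in $y$.
\end{Theorem}

\begin{proof}
The existence of $u_i$ and $v$, and the equation for $v$, follow from \ref{basic}(5). We omit the index $i$. The letter $M'$ denotes exponents depending only on $M$ and $n$.

\textit{Step 1: comparison.} Let $A$ be the selection for $\Lambda=1$, and put $J_y=J_{\bar g^y}$ and $G_y=G_{\bar g^y}$. For $4\leq\ell\leq T/4$ put
\begin{gather*}
B_\ell=\{r\leq4,\ |y|\leq\ell\},\qquad W_\ell=\{r\leq1,\ \ell-2r\leq|y|\leq\ell\},\\
\textstyle a(\ell)=\int_{B_\ell}r^\beta\,d(\lambda_F+\lambda_A),\qquad w(\ell)=(\lambda_F+\lambda_A)(W_\ell)+e^2\ell^{M'}.
\end{gather*}
By \ref{basic}(5), $\lambda_F(B_\ell\cap\{r\geq1/2\})\lesssim e^2\ell^{M'}$.

Let $t=r^{-1}\min\{\ell-|y|,4-r\}$. Apply \ref{cutoff} to $F$ with $1-t$, and to $A$ with $t-1$. This gives a set $F'$ which agrees with $F$ where $t\leq0$, with $\KK$ near $t=1$, and with $A$ where $t\geq2$. Since $\lambda_A$ is concentrated on $\{r\leq1\}$,
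\[ \en_g(F')(B_\ell)\leq\en_g(A)(B_\ell)+\Gamma w(\ell). \]
For every Borel set $B\subseteq B_\ell$ and every $\theta>0$, splitting $B$ along $|d|=\theta r^{-2}$ gives $\int_Br^{-2}\leq\Gamma\theta\ell^m+\theta^{-1}\int_B|d|$. We apply this to the parts of $F\sd\KK$ and $F'\sd\KK$ in $B_\ell$. For any fixed $\alpha>0$ we obtain
\[ \textstyle \int_{F\sd F'}|h_g|\leq\Gamma_\alpha w(\ell)+\alpha\,a(\ell). \]
The $\lambda_F+\lambda_A$ measure of $B_\ell\cap\{r\leq2e^{2/7}\}$ is $O(e^2\ell^m)$. So, by (1) and \ref{basic}(2), replacing $g$ by $\bar g$ in $\en_g(F)(B_\ell)$ and $\en_g(A)(B_\ell)$ costs at most $\Gamma\delta(a(\ell)+w(\ell))$. The minimality of $F$, \ref{basic}(1) and the definition of a selection now give
\[ \en_{\bar g}(F)(B_\ell)+\frac{\kappa^2}2\int_{B_\ell}r^\beta d\lambda_A\leq-\int_{\B(0,\ell)}G_y\,dy+\Gamma_\alpha w(\ell)+(\alpha+\Gamma\delta)a(\ell). \]

For the lower bound apply \ref{cutoff} to $F$ with $r^{-1}\min\{\ell-|y|,1-r\}$. All slices of the resulting set $F''$ are competitors. By \ref{basic}(3), applied with the positive weight $1-\kappa^2r^\beta$ on the boundary term,
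\[ \int_{\B(0,\ell)}J_y(F''_y)\,dy+\frac{\kappa^2}2\int_{B_\ell}r^\beta d\lambda_F\leq\en_{\bar g}(F)(B_\ell)+\Gamma w(\ell). \]
Choosing $\alpha=\kappa^2/4$ and adding the last two inequalities, we find for large $i$
\begin{equation}\label{caccioppoli}
\textstyle \int_{\B(0,\ell)}\big(J_y(F''_y)+G_y\big)\,dy+a(\ell)\lesssim w(\ell).
\end{equation}
The integrand on the left is nonnegative.

\textit{Step 2: absence of concentration.} The set $W_\ell$ has width $2r$ at distance $r$ from the axis, and $\beta<1$. Hence
\[ \textstyle \int_j^{j+1}w(\ell)\,d\ell\lesssim a(j+2)-a(j-2)+e^2j^{M'}. \]
With \eqref{caccioppoli} this gives $a(j-2)\leq\theta a(j+2)+\Gamma e^2j^{M'}$ for a fixed $\theta<1$. We iterate until $j$ is about $T/4$. Since $a(T/4)\lesssim T^m$ and $\theta^{T/40}T^m\leq e^2$ for large $i$, we conclude that $a(j)\lesssim e^2j^{M'}$ for $j\leq T/8$. In particular
\[ \textstyle \int_{(F\sd\KK)\cap B_j\cap\{r\leq s\}}|d|\lesssim s\,e^2j^{M'}\quad\text{for }s\leq1, \]
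which implies the asserted convergence. In the limit,
\begin{equation}\label{weighted}
\textstyle \int_{\CC\cap\UU(0,\rho)}r^{\beta-2}|v|_1^2\lesssim\rho^{M'}\quad\text{for }\rho\geq1.
\end{equation}

\textit{Step 3: the first mode.} Suppose $\omega_1<1/2$. We claim that
\begin{equation}\label{firstmode}
\textstyle \int_{\B(0,\rho)}\int_0^{1/2}|\partial_rv^1|^2\,r\,dr\,dy\lesssim\rho^{M'}\quad\text{for }\rho\geq1.
\end{equation}
For $|y|<\ell-1$, the slice $F''_y$ is obtained from $F_y$ by multiplying its graph function by a fixed cut off function of $r$. Put $D_i^1(y)=e^{-2}(J_y(F''_y)+G_y+N(F''_y))$. By Step 2 we can choose $\ell$ comparable to $\rho$ with $w(\ell)\lesssim e^2\rho^{M'}$. Then \eqref{caccioppoli} gives $\int_{\B(0,\rho)}D_i^1\lesssim\rho^{M'}$ for large $i$.

The same argument applies to $F/\Lambda$. Let $D_i^\Lambda(y)$ be the resulting function, evaluated at $y/\Lambda$, and set it equal to $0$ for the finitely many $i$ for which the estimate is not available. For fixed $\rho$ choose $c_\Lambda>0$, with $c_1=1$, so small that $D=\liminf_i\sum_\Lambda c_\Lambda D_i^\Lambda$ has integral $O(\rho^{M'})$ over $\B(0,\rho)$. This is possible by Fatou's lemma.

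We may assume that almost every $y$ belongs to $Y_i$ for all large $i$. Fix such a $y$ with $D(y)<\infty$, and a subsequence realizing $D(y)$. By \ref{singularslices}(1), applied at each scale $\Lambda$, the hypothesis of \ref{singularslices}(2) holds. So the inner integral in \eqref{firstmode} is at most $\Gamma(1+D(y))$, and the claim follows.

\textit{Step 4: $v$ is a polynomial in $y$.} Each mode satisfies
\[ (\partial_r^2+r^{-1}\partial_r-\omega_j^2r^{-2}+\Delta_y)v^j=f^j. \]
Let $\hat v(r)$ be the Fourier transform of $v^j(r,\cdot)$, and let $\zeta(\xi)$ be smooth with compact support in $\R^m\sim\{0\}$. Let $\mathcal B$ be one of the modified Bessel functions $\mathrm I_{\omega_j}$ and $\mathrm K_{\omega_j}$. Since the transform of $f^j$ is supported at $0$, the Wronskian
\[ r\big\langle\partial_r\hat v(r),\zeta\,\mathcal B(r|\xi|)\big\rangle-r\big\langle\hat v(r),\zeta\,\partial_r\mathcal B(r|\xi|)\big\rangle \]
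does not depend on $r$. For $\mathrm K_{\omega_j}$ it vanishes, by exponential decay and \eqref{weighted}.

For $\mathrm I_{\omega_j}$ let $r\to0$, and measure $v^j(r,\cdot)$ in $L^2$ with the weight $(1+|y|)^{-M'-1}$. By \eqref{weighted}, $v^j$ and $r\partial_rv^j$ are $o(r^{-\beta/2})$ along a sequence of radii, while $\mathrm I_{\omega_j}=O(r^{\omega_j})$. So the Wronskian vanishes if $\omega_j\geq\beta/2$. The only other case is $j=1$ with $\omega_1<1/2$. Then \eqref{firstmode} gives $v^1=O(|\log r|^{1/2})$, and $r\partial_rv^1\to0$ along a sequence. The Wronskian vanishes again, because $r\partial_r\mathrm I_{\omega_1}$ is bounded by a positive power of $r$.

The two Bessel functions are linearly independent and $\zeta$ is arbitrary. Hence $\hat v(r)$ is supported at $0$. Thus each $v^j$ is a polynomial in $y$, and its degree is bounded independently of $j$ by \eqref{weighted}.
\end{proof}

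\section{Taylor expansions and rectifiability}\label{sec:taylor}

\begin{Definition}
A set $\Omega$ of least perimeter in $\UU(a,2)$ is \textit{$\delta$ conical at $a$} if $a$ is a singular point of its boundary and there is $u:\CC\to\R$ with $|u|_1\leq\delta r$ such that $\Omega-a$ and $\sub u$ agree in $\UU(0,2)\cap\{r>\delta|y|\}$. We then write $u^a=u(\cdot,0)$.

Suppose $a=0$ and $\phi:\R^m\to\R^8$ is a polynomial with $\phi(0)=0$ and $|\Der\phi(0)|\lesssim\delta$. Near $0$ the set $\{(x,y):(x+\phi(y),y)\in\Omega\}$ agrees in $\{|y|\leq2r\}$ with some $\sub u_\phi$. The Taylor polynomial of $u_\phi$ of degree $k$ in the variable $y$, at $y=0$, depends only on the $k$ jet of $\phi$.

For a map $\phi$ and a function $p$ on $\CC$, define $f$ by $f(x+\phi(y),y)=d(x)-\vartheta(x)p(\pi(x),y)$. The \textit{model} of $(\phi,p)$ is the set $\{f<0\}$, and the \textit{excess} is
\[ \textstyle X(\phi,p;z,\rho)=\big(\rho^{-n-1}\int_{(\Omega\sd\{f<0\})\cap\UU(z,\rho)}|f|\big)^{1/2}. \]
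\end{Definition}

\begin{Remark}\label{triangle}
For small $\delta$, elliptic estimates give $|u|_j\leq\Gamma_j\delta r$ in $\UU(0,1)\cap\{r\geq2\delta|y|\}$. A set of diameter at most $1$ consisting of $\delta$ conical points is a graph over a subset of $\R^m$, with Lipschitz constant at most $\delta$.

Suppose $|p|_2/r$, $|\Der\phi|$ and $|\phi(z_y)-z_x|/\rho$ are small. Changing $\phi$ or $p$ by at most $s\rho$ increases the excess at most to $\Gamma(X+s)$. Conversely, suppose $\phi-\phi'$ is a polynomial of bounded degree whose supremum over $\B(z_y,\rho)$ is $s\rho$, with $s$ small. Then $s$ is at most $\Gamma$ times the sum of the two excesses. This holds because $c\mapsto c\bullet\nu$ is injective, and every point between the two models contributes to one of the two integrals.
\end{Remark}

\begin{Theorem}\label{expansion}
Suppose $k\geq0$ is an integer and $0<\epsilon<1$. Suppose $\delta$ is small, depending on $K$, $m$, $k$ and $\epsilon$, and $Z$ is a compact set of diameter at most $1$ at whose points $\Omega$ is $\delta$ conical.

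Then $\Haus m$ almost all of $Z$ is a countable union of sets $Z'$, for each of which there is $R_0>0$ with the following property. For $a\in Z'$, translated to $0$, there is a polynomial $\phi$ of degree at most $k+1$, with coefficients bounded by $1/R_0$, $\phi(0)=0$ and $|\Der\phi(0)|\lesssim\delta$, such that the Taylor polynomial $p$ of degree $k$ of $u_\phi$ satisfies, for $r\leq R\leq R_0$:
\begin{enumerate}
\item $|\Der_y^iu_\phi|_j\leq\Gamma_jr^{1-\epsilon}$ for $1\leq i\leq k+1$, $j\geq0$ and $|y|\leq2^{-k}r$;
\item $|b_x-\phi(b_y)|\leq R^{k+2-\epsilon}$ and $|u^b-p(\cdot,b_y)|_3\leq R^{k+1-\epsilon}r^{1-\epsilon}$ for $b\in Z'\cap\B(0,R)$;
\item $X(\phi,p;0,R)\leq R^{k+1-\epsilon}$.
\end{enumerate}
The constants $\Gamma_j$ do not depend on $\Omega$ and $Z$.
\end{Theorem}

\begin{proof}
We use induction on $k$. It is enough to prove the conclusion with $5\epsilon$ in place of $\epsilon$, when $\epsilon<1/10$ and none of the numbers $1-\epsilon-i$, for integers $i\geq0$, is indicial. Let $q=32(k+1)$, which determines $\beta$ and $\kappa$. Let $P=4(k+1)/\epsilon$, and choose $\epsilon'>0$ with $P\epsilon'\leq1/100$ and $3\epsilon'\leq1-\beta$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and equal to $1$ on $[2,\infty]$.

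If $k\geq1$, let $Z'$ be one of the sets given by the theorem for $k-1$ and $\epsilon'$, with polynomials $\phi_a^0$ and $p_a^0$. If $k=0$, let $Z'=Z$ and $\phi_a^0=0$. The sets $Z'$ need not be measurable, and densities refer to the outer measure of projections onto $\R^m$.

\textit{Step 1: reference integrands and good points.} For $w:C\to\R$ put $\Xi_w(x)=x+\vartheta(x)(w\nu)(\pi(x))$. For a linear map $S:\R^m\to\R^8$, let $g[S,w]$ be the split integrand of the metric with the two blocks
\[ \Der\Xi_w^*\,(1+SS^*)^{-1}\Der\Xi_w\qquad\text{and}\qquad1+S^*S. \]
Suppose $k\geq1$ and $R$ is dyadic and small. Divide $\R^m$ into cubes of side $R^{3/4}$. For each cube meeting the projection of $Z'$ choose $a'\in Z'$ above it, and define over this cube
\[ \bar g(\cdot,y)=g\Big[\Der\phi^0_{a'}(y-a'_y),\ u^{a'}+\chi(r/R^P)\big(p^0_{a'}(\cdot,y-a'_y)-u^{a'}\big)\Big]. \]
For each dyadic $\varrho\in[R^P,R^{7/8}]$, rescale $x$ by $\varrho$ and $y$ by $R^{3/4}$, and apply \ref{selection} with $t=R^{1/16}$. Its hypotheses follow from (1) for $k-1$. The union $Y_R$ of all the exceptional sets has measure $O(R^{1/64}|\log R|)$, which is summable over dyadic $R$. If $k=0$ put $Y_R=\varnothing$.

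By the Borel--Cantelli lemma and the density theorem, almost all of $Z'$ is a countable union of sets $Z''$ with the following property, for some $R_1>0$. If $b\in Z''$, then $b_y\notin Y_R$ for dyadic $R\leq R_1$, and in every ball $\B(b_y,\rho)$ with $\rho\leq R_1$ the set $Z'$ has density at least $1/2$ and $Z$ has density at least $1-\delta$.

It suffices to prove the conclusion at every density point $a$ of $Z''$, for $b\in Z''$ and with $R_0$ depending on $a$. We assume $a=0$. From now on $R$ is as small as we please, depending on $\Omega$, $a$ and $\delta$. Constants denoted by $\Gamma$ are independent of these.

\textit{Step 2: the models.} Let $\phi=\phi_a^0+Q$, where $Q$ is a homogeneous polynomial of degree $k+1$. The Taylor polynomial $p$ of degree $k$ of $u_\phi$ does not depend on $Q$. Its coefficients of positive degree are $O(r^{1-\epsilon'})$, together with their scale invariant derivatives. Put
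\[ \tilde p=u^a+\chi(r/|y|^P)(p-u^a),\qquad X(Q,\rho)=X(\phi,\tilde p;0,\rho). \]
Then $|\tilde p|_j\leq\Gamma_j(\delta+|z|^{1/2})r$. Replacing $\tilde p$ by $p$ changes the excess by $O(\rho^{k+2})$. By (3) for $k-1$ and \ref{triangle}, or by conicality if $k=0$,
\begin{equation}\label{start}
X(0,\rho)\lesssim\rho^{k-\epsilon'}\quad\text{if }k\geq1,\qquad X(0,\rho)\lesssim\delta\quad\text{if }k=0.
\end{equation}
We call $(R,Q,e)$ \textit{admissible} if $R$ is dyadic and small, $R^{k+1-3\epsilon}\leq e\lesssim\delta$, $|Q|\leq R^{-2\epsilon'}$, $|Q|\lesssim\delta$ in case $k=0$, and
\begin{equation}\label{wedge}
X(Q,\rho)\leq e\max\big\{(\rho/R)^{k-\epsilon},(\rho/R)^{k+1-3\epsilon}\big\}\quad\text{for }\rho\leq R^{3/4}.
\end{equation}

For such a triple we estimate the mean curvature $H$ of the model in $\{|z|\leq2R^{7/8}\}$. The mean curvature of the hypersurface parametrized by $(\phi(y)+x+u(x,y)\nu(x),y)$ has the form
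\[ r^{-1}\mathcal H(x/r,\,u/r,\,\Der u,\,r\Der^2u,\,\Der\phi,\,r\Der^2\phi), \]
with $\mathcal H$ smooth. It vanishes for $u=u_\phi$. Differentiate this equation $k+1$ times in $y$, on a region of size $r$ rescaled to unit size. Since $\Der^{k+2}\phi=0$, we obtain a linear elliptic equation for $\Der_y^{k+1}u_\phi=\Der_y^{k+1}(u_\phi-p)$. Its right hand side consists of products of derivatives of order at most $k$ in $y$ of the arguments of $\mathcal H$. By (1) for $k-1$ and $|Q|\lesssim r^{-3\epsilon'}$, it is $O(r^{k+1-\epsilon})$ in each norm $|\cdot|_j$. Interior estimates give
\begin{equation}\label{top}
r^k|\Der_y^{k+1}u_\phi|_j\leq\Gamma_j\theta(r)\quad\text{for }|y|\leq2^{-k}r,\qquad\theta(r)=X(Q,8r)+r^{k+1-\epsilon}.
\end{equation}

Now insert $u=p$ in $\mathcal H$, and expand in $y$ at $0$ to order $k$. The coefficients differ from those for $u_\phi$, which vanish, only through the derivatives of $u_\phi$ of orders $k+1$ and $k+2$ in $y$. So this Taylor polynomial is $O(\theta(r)(1+|y|/r)^k)$. Where $r\geq2|y|^P$ the remainder is $O(|y|^{k+1}r^{-\epsilon})$. Where $r\leq2|y|^P$ we have $r|H|\lesssim1\lesssim|y|^{k+1}r^{-\epsilon}$. Hence \eqref{wedge} gives
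\begin{equation}\label{curvature}
r|H|\lesssim e\,(R/r)^\epsilon(1+|z|/R)^{k+2}.
\end{equation}
Moreover, where $r$ and $|z|$ are comparable to $R$, the function $RH/e$ differs by $O(R^{2\epsilon})$ from a polynomial in $y$ of degree at most $k$.

For $b\in Z''\cap\B(0,R)$ put
\[ c_b=b_x-\phi(b_y),\qquad X_b(\rho)=X(\phi+c_b,\tilde p;b,\rho). \]
This is the excess of the model translated so that its axis passes through $b$. We have $|c_b|\lesssim\delta R$ and $X_b\lesssim\delta$.

\textit{Step 3: verification of the hypotheses of \ref{blowup}.} Consider a sequence of these configurations with $\delta\to0$ and admissible $(R,Q,e)$. Suppose $b\in Z''\cap\B(0,R)$, $\varrho\leq R$ is dyadic, $\hat e\to0$, and
\begin{equation}\label{secondary}
\hat e\geq e(R/\varrho)^\epsilon,\qquad X_b(\rho)\lesssim\hat e\,(\rho/\varrho)^{k+1}\quad\text{for }\varrho\leq\rho\leq R^{7/8}.
\end{equation}
We show that \ref{blowup} applies at $b$ and scale $\varrho$, with $\hat e$ in place of $e_i$.

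Let $\Xi(x,y)=\Xi_{\tilde p(\cdot,y)}(x)$ and $B=-(1+\Der\phi^*\Der\phi)^{-1}\Der\phi^*$. Define
\[ \Phi(x,y)=\big(c_b+\phi(y')+\Xi(x,y'),\,y'\big),\qquad y'=y+B(y)\Xi(x,y). \]
This map sends $\KK$ to the translated model and $(0,b_y)$ to $b$, and $|\Der\Phi-1|_5\lesssim\delta$. Let $g$ be the integrand of the pull back of the Euclidean metric by $\Phi$. Then $F=\Phi^{-1}[\Omega]$ minimizes $\Per_g$. The choice of $B$ removes the mixed terms of the metric on the axis, and differentiation of $\Phi$ gives
\begin{equation}\label{split}
\big|g-g[\Der\phi(y),p(\cdot,y)]\big|_2\lesssim r^{1-3\epsilon'}\quad\text{for }r\geq R^{3P/4},\ |z|\leq R^{7/8}.
\end{equation}
If $k=0$, then $g$ is split and independent of $y$. We take $\bar g=g$ and use \ref{constant}.

If $k\geq1$, we take the integrand $\bar g$ of Step 1 for the cube containing $b_y$. We apply (2) for $k-1$ at $a$ and at $a'$, with radius comparable to $R^{3/4}$, to the points of $Z'$ above $\B(0,R^{3/4})$. These fill half of this ball, and a polynomial of bounded degree is controlled on a ball by its values on such a subset. So, for $|y|\leq R^{3/4}$,
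\[ |\Der\phi_a^0(y)-\Der\phi^0_{a'}(y-a'_y)|+r^{\epsilon'-1}|p_a^0(\cdot,y)-p^0_{a'}(\cdot,y-a'_y)|_3\lesssim R^{3(k-\epsilon')/4}. \]
Passing from $(\phi_a^0,p_a^0)$ to $(\phi,p)$ adds terms of order $|y|^kR^{-2\epsilon'}$. With \eqref{split} we get $|g-\bar g|_2\lesssim R^{2k/3}+r^{1-3\epsilon'}$ in the region of \eqref{split}.

By \eqref{secondary}, $\hat e\geq R^{k+1}$ and $\varrho\geq R^{1+(k+1)/\epsilon}$. So that region contains all relevant points with $r\geq\varrho\hat e^{2/7}$. Since $2k/3>2(k+1)/7$ and $1-3\epsilon'\geq\beta$, condition \ref{blowup}(1) holds after rescaling by $\varrho$. Condition \ref{blowup}(3) holds because $b_y\notin Y_R$, $\Lambda\varrho R^{-3/4}\leq t^2$, $(\log\hat e)^2\leq1/t$ and $t^q\leq\hat e^2$.

For every $k$, condition \ref{blowup}(2) follows from \eqref{curvature} and \eqref{secondary}. Finally, if $z\in Z$ and $\Phi^{-1}(z)=(x_0,y)$, then $\Phi(\cdot,y)$ takes values in the region where $\Omega$ is a subgraph around $z$. Thus the rescaled slice $F_y$ agrees with a $\delta^{1/2}$ cone, provided $|z-b|\leq\delta^{-1/4}\varrho$. The map $z_y\mapsto y$ distorts distances by a factor $1+O(\delta)$, and $Z$ has density at least $1-\delta$ around $b_y$. This gives \ref{blowup}(4).

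Since $\Der\Phi\to1$, the resulting function $v$ is the limit of the height of $\partial\Omega$ over the translated model, divided by $\hat e\varrho$. Moreover $X_b(\rho\varrho)^2/\hat e^2\to\frac12\rho^{-n-1}\int_{\CC\cap\UU(0,\rho)}v^2$.

\textit{Step 4: estimates at nearby singular points.} We claim that, for small $\delta$, admissible $(R,Q,e)$ and $b\in Z''\cap\B(0,R)$,
\begin{equation}\label{persistence}
|c_b|\lesssim eR,\qquad X_b(\rho)\lesssim e(R/\rho)^\epsilon\quad\text{for }\rho\leq R.
\end{equation}
First we prove the second estimate with $e'=e+|c_b|/R$ in place of $e$. By \ref{triangle} and \eqref{wedge}, $X_b(\rho)\lesssim e'(\rho/R)^{k+1}$ for $R\leq\rho\leq R^{7/8}$. Let $\varrho$ maximize $X_b(\rho)\rho^\epsilon$ among dyadic $\rho\leq R$, and put $\hat e=X_b(\varrho)$. If the estimate fails, there is a sequence with $\delta\to0$ and $e'(R/\varrho)^\epsilon=o(\hat e)$. Then $\varrho/R\to0$ and \eqref{secondary} holds.

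By Step 3 and \eqref{curvature} we obtain a nonzero solution $v$ of $(L+\Delta_y)v=0$ which is a polynomial in $y$, say of degree $D$. It satisfies $\int_{\CC\cap\UU(0,\rho)}v^2\lesssim\rho^{n+1-2\epsilon}$ for all $\rho>0$. Its coefficients of degree $D$ are then solutions of $Lw=0$ bounded by $\Gamma r^{1-\epsilon-D}$. They vanish by \ref{neck}, which is a contradiction.

Next compare the translated and the untranslated model in $\UU(b,sR)$, for small fixed $s$. By \ref{triangle},
\[ |c_b|/(sR)\lesssim s^{-(n+1)/2}e+s^{-\epsilon}e'. \]
Choosing $s$ small we get $|c_b|\lesssim eR$, and \eqref{persistence} follows.

\textit{Step 5: decay of the excess.} Fix a small $c_0$. For dyadic $\rho$ let $Q_\rho$ minimize $X(Q,\rho)$ subject to $|Q|\rho^k\leq c_0$, and let $X(\rho)$ be the minimum. By \ref{triangle},
\begin{equation}\label{chain}
|Q_\rho|\rho^k\lesssim X(0,\rho),\qquad|Q_\rho-Q_{\rho/2}|\rho^k\lesssim X(\rho).
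\end{equation}
We claim that $X(\rho)=O(\rho^{k+1-3\epsilon})$ as $\rho\to0$, if $\delta$ is small.

Suppose this fails along a sequence with $\delta\to0$. For each term there are arbitrarily small $R'$ at which $X(\rho)\rho^{-(k+1-3\epsilon)}$ is at least $1$ and exceeds its values at all larger dyadic radii below a fixed one. By \eqref{start} we may choose $R\leq R'$ maximizing $X(\rho)\rho^{-(k-\epsilon)}$ over dyadic $\rho\leq R'$. Then $X(\rho)$ satisfies the bound in \eqref{wedge} with $e=X(R)$. Summing \eqref{chain} and using \ref{triangle}, we see that $(R,Q_R,e)$ is admissible with $e=\Gamma X(R)$.

Apply Step 3 with $b=0$, $\varrho=R$ and $\hat e=e$. We obtain a nonzero polynomial $v=\sum y^\alpha v_\alpha(x)$ such that $(L+\Delta_y)v$ has degree at most $k$. By \eqref{top}, $v_\alpha=0$ for $|\alpha|\leq k$. Let $D\geq k+1$ be the degree of $v$, and let $|\alpha|=D$. Then $Lv_\alpha=0$, and \eqref{wedge} gives
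\begin{equation}\label{infinity}
v_\alpha=O(r^{k+2-3\epsilon-D})\quad\text{as }r\to\infty.
\end{equation}

Since $0$ is a density point of $Z''$, each point $(0,y_0)$ with $|y_0|<1/2$ is a limit of points $b/R$ with $b\in Z''$. By \eqref{persistence} there is $c\in\R^8$, depending on $y_0$, such that
\[ \textstyle \int_{\CC\cap\UU((0,y_0),\rho)}(v-c\bullet\nu)^2\lesssim\rho^{n+1-2\epsilon}\quad\text{for }\rho\leq1. \]
Now $v_\alpha$ is a multiple of a finite difference of $v$ in $y$. Hence $v_\alpha-c_\alpha\bullet\nu=O(r^{1-\epsilon})$ as $r\to0$, for some $c_\alpha\in\R^8$. By \eqref{infinity} the same bound holds at infinity, so $v_\alpha=c_\alpha\bullet\nu$ by \ref{neck}. Some $c_\alpha$ is not zero, and therefore \eqref{infinity} forces $D=k+1$.

Thus $v=Q'(y)\bullet\nu$, where $Q'$ is homogeneous of degree $k+1$. The polynomial $Q_R+eR^{-k}Q'$ satisfies the constraint, by \eqref{start} and \eqref{chain}. Its excess at radius $R$ is $o(e)$. Away from the axis this follows from the convergence to $v$, and near the axis from the absence of concentration in \ref{blowup}. This contradicts $X(R)=e/\Gamma$.

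\textit{Step 6: conclusion.} By Step 5 and \eqref{chain}, $Q_\rho$ converges to some $Q$, and $X(Q,\rho)\leq\Gamma_a\rho^{k+1-3\epsilon}$ with $\Gamma_a\geq1$ depending on $a$. This gives (3), with $5\epsilon$ in place of $\epsilon$. For all small dyadic $R$ the triple $(R,Q,\Gamma_aR^{k+1-3\epsilon})$ is admissible. So (1) follows from \eqref{top} and the induction hypothesis, and the first part of (2) follows from \eqref{persistence}.

For the second part of (2) suppose first $r\geq\Gamma R^P$. At distance $r$ from $b$, near the slice through $b$, the boundaries of $\Omega$ and of the translated model have bounded scale invariant derivatives of all orders. Interpolating these bounds with \eqref{persistence} gives
\[ r^{-1}|u^b-p(\cdot,b_y)|_3\lesssim\big(e(R/r)^\epsilon\big)^{1-\epsilon/(k+1)}\lesssim\Gamma_aR^{k+1-4\epsilon}r^{-\epsilon}. \]
For $r\leq\Gamma R^P$ the left side is $O(r^{-\epsilon'})$, which is less than $R^{k+1}r^{-\epsilon}$.
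\end{proof}

\begin{proof}[Proof of \ref{main}]
Locally $T$ is a locally finite sum of boundaries of nested sets of least perimeter, see \cite[27.6, \S37]{Sim83}. By the maximum principle, $S$ is contained in the union of their singular sets. So we may assume that $T$ is the boundary of one such set $\Omega$.

By \cite{Sim95}, at $\Haus m$ almost every point of $S$ the set $\Omega$ has a unique tangent cone, and this cone is a rotation of $K\times\R^m$ for some $K$ as in section \ref{sec:cones}. Fix $k$, and for each $K$ let $\delta$ be as in \ref{expansion} with $\epsilon=1/2$. If the tangent cone at a point is unique and close enough to $K\times\R^m$, the regularity theorem shows that every large dilation of $\Omega$ is $\delta$ conical at the corresponding point. The space of cones is separable, and conicality is a closed condition. Hence $\Haus m$ almost all of $S$ is covered by countably many compact sets $Z$ to which \ref{expansion} applies after a rotation and a dilation.

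Each resulting set $Z'$ has finite $\Haus m$ measure. By \ref{expansion}(2), for $a\in Z'$ the set $Z'\cap\B(a,R)$ lies within distance $o(R^{k+1})$ of a polynomial graph through $a$. By the criterion \cite[5.4]{San}, a set with these properties is countably $(\Haus m,m)$ rectifiable of class $k+1$. So $S$ is countably $(\Haus m,m)$ rectifiable of every finite class.

It remains to pass to class $\infty$. Let $Z$ be one of the compact sets above. It is the graph of a Lipschitzian function $f$ on a compact subset of $\R^m$. Given $\theta>0$, for each $k\geq1$ there is a function $f_k$ of class $k$ on $\R^m$ which agrees with $f$ outside a set of measure $2^{-k}\theta$. At almost every point where all $f_k$ agree with $f$, we have $\Der^if_k=\Der^if_l$ whenever $i\leq k\leq l$. On any compact set of such points these derivatives form a Whitney field of class $\infty$. By Whitney's extension theorem \cite{Whi}, $f$ agrees with a function of class $\infty$ outside a set of measure $2\theta$. Since $\theta$ is arbitrary, the conclusion follows.
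\end{proof}

\begin{Remark}
The inequality $\beta<1$, and with it the dimension seven of $C$, is essential in Step 2 of \ref{blowup}. For this reason our argument does not address the lower dimensional strata of $S$.
\end{Remark}

\begin{thebibliography}{CHS84}
\small
\bibitem[Alb94]{Alb} G.~Alberti. On the structure of singular sets of convex functions. \emph{Calc. Var. Partial Differential Equations}, 2:17--27, 1994.
\bibitem[AS94]{AS} G.~Anzellotti and R.~Serapioni. $\mathscr C^k$-rectifiable sets. \emph{J. Reine Angew. Math.}, 453:1--20, 1994.
\bibitem[BDF25]{BDF} C.~Brena, C.~De~Lellis, and F.~Franceschini. $C^\infty$ rectifiability of stationary varifolds. arXiv:2503.00649, 2025.
\bibitem[CHS84]{CHS} L.~Caffarelli, R.~Hardt, and L.~Simon. Minimal surfaces with isolated singularities. \emph{Manuscripta Math.}, 48:1--18, 1984.
\bibitem[DM14]{DM} G.~De~Philippis and F.~Maggi. Sharp stability inequalities for the Plateau problem. \emph{J. Differential Geom.}, 96:399--456, 2014.
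\bibitem[DS02]{DS} F.~Duzaar and K.~Steffen. Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals. \emph{J. Reine Angew. Math.}, 546:73--138, 2002.
\bibitem[Fed69]{Fed69} H.~Federer. \emph{Geometric measure theory}. Springer, 1969.
\bibitem[Fed70]{Fed70} H.~Federer. The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension. \emph{Bull. Amer. Math. Soc.}, 76:767--771, 1970.
\bibitem[FZ25]{FZ} F.~Franceschini and W.~Zato\'n. $C^\infty$ partial regularity of the singular set in the obstacle problem. \emph{Anal. PDE}, 18, 2025.
\bibitem[HS85]{HS} R.~Hardt and L.~Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.}, 362:102--129, 1985.
\bibitem[Lin87]{Lin} F.-H. Lin. Minimality and stability of minimal hypersurfaces. \emph{Bull. Austral. Math. Soc.}, 36:209--214, 1987.
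\bibitem[Liu26]{Liu} Z.~Liu. On Simon's area-minimizing hypersurfaces with fractal singular sets. arXiv:2609.31615, 2026.
\bibitem[Mag12]{Mag} F.~Maggi. \emph{Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.
\bibitem[Men13]{Men} U.~Menne. Second order rectifiability of integral varifolds of locally bounded first variation. \emph{J. Geom. Anal.}, 23:709--763, 2013.
\bibitem[NV20]{NV} A.~Naber and D.~Valtorta. The singular structure and regularity of stationary varifolds. \emph{J. Eur. Math. Soc.}, 22:3305--3382, 2020.
\bibitem[Ope26]{Ope} OpenAI. Almost-everywhere regularity of stationary integral varifolds. Preprint, github.com/openai/math, 2026.
\bibitem[Per02]{Per} O.~Perdomo. First stability eigenvalue characterization of Clifford hypersurfaces. \emph{Proc. Amer. Math. Soc.}, 130:3379--3384, 2002.
\bibitem[San19]{San} M.~Santilli. Rectifiability and approximate differentiability of higher order for sets. \emph{Indiana Univ. Math. J.}, 68:1013--1046, 2019.
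\bibitem[Sim83]{Sim83} L.~Simon. \emph{Lectures on geometric measure theory}. Australian National University, 1983.
\bibitem[Sim93]{Sim93} L.~Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. \emph{J. Differential Geom.}, 38:585--652, 1993.
\bibitem[Sim95]{Sim95} L.~Simon. Rectifiability of the singular sets of multiplicity $1$ minimal surfaces and energy minimizing maps. In \emph{Surveys in differential geometry, Vol. II}, pages 246--305. International Press, 1995.
\bibitem[Sim97]{Sim97} L.~Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations}, 5:391--407, 1997.
\bibitem[Sim23]{Sim23} L.~Simon. Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$. \emph{Ann. of Math. (2)}, 197:1205--1234, 2023.
\bibitem[SS86]{SS} L.~Simon and B.~Solomon. Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$. \emph{Invent. Math.}, 86:535--551, 1986.
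\bibitem[Sio74]{Sio} P.~Sim\~oes. \emph{A class of minimal cones in $\R^n$, $n\geq8$, that minimize area}. PhD thesis, University of California, Berkeley, 1974.
\bibitem[Sis68]{Sis} J.~Simons. Minimal varieties in Riemannian manifolds. \emph{Ann. of Math. (2)}, 88:62--105, 1968.
\bibitem[Whi34]{Whi} H.~Whitney. Analytic extensions of differentiable functions defined in closed sets. \emph{Trans. Amer. Math. Soc.}, 36:63--89, 1934.
\bibitem[Won93]{Won} R.~Wongkew. Volumes of tubular neighbourhoods of real algebraic varieties. \emph{Pacific J. Math.}, 159:177--184, 1993.
\bibitem[YC04]{YC} Y.~Yomdin and G.~Comte. \emph{Tame geometry with application in smooth analysis}. Lecture Notes in Mathematics 1834. Springer, 2004.
\end{thebibliography}
\end{document}
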